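\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Sk}{\mathcal{S}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\bS}{\mathbf{\Sigma}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\ch}{\operatorname{ch}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notations}[theorem]{Notations}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

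\title{Classification of the irreducible representations of stated skein algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify all irreducible representations of the stated skein algebras of open punctured surfaces and compute their dimensions, for every simply connected simple group, at odd roots of unity satisfying the usual coprimality conditions. The answer depends only on the Bruhat cells of the holonomies around the boundary punctures and on a simple module of the quantum group at each inner puncture. For closed surfaces, we classify the irreducible representations over every character whose stabilizer is a finite extension of a torus. For unpunctured surfaces of genus at least two and groups of rank at least two, we determine the Azumaya locus.
\end{abstract}

\maketitle

\section{Introduction}

\paragraph{\textbf{Skein algebras at roots of unity}}

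We use the terminology of \cite{Ko}. A \textit{punctured surface} $\bS=(\Sigma,\mathcal P)$ consists of a compact connected oriented surface and a finite set of punctures meeting every boundary component. It is \textit{open} if $\partial\Sigma\neq\emptyset$ and \textit{closed} otherwise. The components of $\partial\Sigma\setminus\mathcal P$ are the \textit{boundary arcs}.

Throughout, $G$ is a simply connected simple complex group of rank $r$. We fix opposite Borel subgroups $B^{\pm}$ meeting in a torus $T$, and denote by $\Phi$, $Q$, $P$ and $W$ the root system, the root and weight lattices, and the Weyl group. The parameter $q$ is a root of unity of odd order $N>1$, where $N$ is prime to $|P/Q|$, and to $3$ in type $G_2$.

To these data one attaches the stated skein algebra $\Sk(\bS)$. It was introduced for $\mathrm{SL}_2$ in \cite{Le} and for $\mathrm{SL}_n$ in \cite{LS}; see \cite{BBJ,Ha,BFR1} for general $G$. It is finite over a central copy of the ring of functions on a variety of flat $G$-connections. So, as Bonahon and Wong discovered \cite{BW}, each irreducible representation has a flat connection as its \textit{classical shadow}. The basic problem of the subject is to list the irreducible representations with a given shadow (see the survey \cite{KoSurvey}).

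Most known results concern generic shadows. For $\mathrm{SL}_2$, the unicity theorem of Frohman, Kania-Bartoszynska and L\^e \cite{FKL} says that a generic irreducible representation is determined by its central character. Korinman extended it to open surfaces in \cite{Ko}, and found the generic dimension for a quotient of $\Sk(\bS)$, the reduced stated skein algebra. The generic dimension for $\Sk(\bS)$ itself was computed by Yu \cite{Yu} for $\mathrm{SL}_2$, by Karuo and Wang \cite{KW} for $\mathrm{SL}_n$ without inner punctures, and by Baseilhac, Faitg and Roche \cite{BFR2} for any $G$ and one boundary arc. Ganev, Jordan and Safronov \cite{GJS} found the Azumaya locus for any $G$ when there is one boundary arc and no inner puncture. For closed unpunctured surfaces, they proved that it contains the characters whose stabilizer is the center of $G$.

Much less is known about arbitrary shadows. The algebra of the bigon is the quantum function algebra, whose irreducible representations were classified by De Concini, Lyubashenko and Procesi \cite{DL,DP}. Karuo and Korinman \cite{KK1} treated the reduced $\mathrm{SL}_2$ algebras of most open surfaces.

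\vspace{3mm}
\paragraph{\textbf{Main results}}

We solve the problem for all open surfaces, all groups and all shadows. Let $\bS$ be open, of genus $g$, with $n_\partial$ boundary components and $k$ boundary arcs, and set
$$d:=2g-2+n_\partial+k.$$
A shadow $\rho$ is a flat $G$-connection on $\Sigma\setminus\mathcal P$ trivialized over the boundary arcs. We extract from it the following local data.
\begin{itemize}
\item For a boundary puncture $c$, the holonomy $\rho_c$ along the small arc around $c$ (oriented as in Section \ref{sec_corner}) lies in a Bruhat cell $B^-w_cB^+$. We write $l(w_c)$ for the length of $w_c\in W$.
\item For a boundary component $b$ whose punctures are $c_1,\dots,c_j$ in cyclic order, we set
$$Z_b:=\{\lambda\in P/NP\ |\ w_{c_j}\cdots w_{c_1}\lambda=(-1)^j\lambda\},\qquad Z_\rho:=\prod_bZ_b.$$
\item For an inner puncture $p$, the conjugacy class of the holonomy around $p$ determines a finite dimensional quotient $U_p$ of the De Concini--Kac quantum group \cite{DKP}. A \textit{labelling} is a family $L=(L_p)_p$, where $L_p$ is an isomorphism class of simple $U_p$-modules.
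\end{itemize}

\begin{theorem}\label{theorem1}
Let $\bS$ be open and let $\rho$ be any shadow. The irreducible representations of $\Sk(\bS)$ with shadow $\rho$ fall into families indexed by the labellings $L$. Each family has exactly $|Z_\rho|$ members. They are twists of one another by $N$-torsion points of $T^k$, and their common dimension is
$$\left(\frac{N^{\,d\dim G-\sum_cl(w_c)}}{|Z_\rho|}\right)^{1/2}\ \prod_p\dim L_p .$$
\end{theorem}

The members of a family are distinguished by the scalars through which certain products of corner arcs act (Section \ref{sec_classification}). Without inner punctures the answer is completely explicit. The simple $U_p$-modules cannot be removed from the statement, because $U_p$ is itself a fiber of the algebra of the once-punctured monogon.

The Azumaya locus consists of the central characters of the irreducible representations of maximal dimension. Theorem \ref{theorem1} determines it.

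\begin{corollary}\label{corollary1}
Suppose that $\bS$ is open, with $m$ inner punctures, and that $n_{ev}$ of its boundary components carry an even number of punctures. The maximal dimension of an irreducible representation of $\Sk(\bS)$ is
$$N^{(d\dim G-rn_{ev}+m|\Phi|)/2}.$$
An irreducible representation has this dimension if and only if:
\begin{enumerate}
\item every $L_p$ has dimension $N^{|\Phi|/2}$;
\item on each boundary component with an odd number of punctures, every $w_c$ is trivial;
\item on each of the other components, no simple reflection occurs twice in the concatenation of reduced words for the $w_c$.
\end{enumerate}
\end{corollary}

When $\bS$ is closed, $\Sk(\bS)$ is obtained from the algebra of an open surface by quantum Hamiltonian reduction (Section \ref{sec_closed}). Its shadows are the conjugacy classes of completely reducible representations $\rho:\pi_1(\Sigma\setminus\mathcal P)\to G$. We write $R_\rho\subset G$ for the stabilizer of $\rho$.

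\begin{theorem}\label{theorem2}
Let $\bS$ be closed.
\begin{enumerate}
\item Suppose that the identity component of $R_\rho$ is a torus. Each labelling $L$ determines a finite dimensional space $H(\rho,L)$ (Definition \ref{def_H}), on which the stabilizer of $L$ in $R_\rho$ acts projectively. The irreducible representations with shadow $\rho$ are the multiplicity spaces of the irreducible constituents $\tau$ of these spaces. They are classified by the pairs $(L,\tau)$ up to conjugation by $R_\rho$.
\item Suppose moreover that $\mathcal P=\emptyset$ and $g\geq2$. Then $H(\rho)$ has dimension $D:=N^{(g-1)\dim G}$. If $R_\rho=T$, the irreducible representations with shadow $\rho$ are indexed by the $\chi\in Q$ such that the coefficient $m_\chi$ of $e^{N\chi}$ in
$$\prod_{\alpha\in\Phi}\bigl(1+e^\alpha+\dots+e^{(N-1)\alpha}\bigr)^{g-1}$$
is non-zero, and their dimensions are $N^{rg}m_\chi$.
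\item If $\mathcal P=\emptyset$, $g\geq2$ and $r\geq 2$, then the fiber of $\Sk(\bS)$ at an arbitrary shadow $\rho$ is isomorphic to $\mathrm{Mat}_D(\C)$ if and only if $R_\rho$ is the center of $G$.
\end{enumerate}
\end{theorem}

The ``if'' part of (3) is due to \cite{GJS}. The equivalence is a higher rank counterpart of a conjecture of L\^e and Yu \cite{LY}. On closed surfaces, we do not classify the representations whose shadow has a stabilizer containing non-trivial unipotent elements.

\vspace{3mm}
\paragraph{\textbf{Plan of the paper}}

Section \ref{sec_prelim} recalls the facts we need and introduces gauge transformations of ideals. In Section \ref{sec_corner} we study how corner arcs act on simple modules, adapting Joseph's normal elements in quantum function algebras \cite{Jo}. In Section \ref{sec_stable} we find the maximal ideals among those stable under the small quantum group; the tool is the encircling argument familiar from modular categories \cite{Ly}. Section \ref{sec_classification} contains the main step: passing from a Bruhat cell to an adjacent larger one replaces the semisimple quotient of the fiber by its crossed product with $\mathbb Z/N\mathbb Z$. This is inspired by the tensor product constructions of Soibelman and of \cite{DP}. Closed surfaces are treated in Section \ref{sec_closed}.

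\section{Quantum groups and stated skein algebras}\label{sec_prelim}

\subsection{Quantum groups}

Let $U$ be Lusztig's divided power quantum group at $q$, with $\Delta(E_\alpha)=E_\alpha\otimes1+K_\alpha\otimes E_\alpha$. Let $\mathcal C$ be its category of finite dimensional weight modules and $\uu\subset U$ the small quantum group. By our assumptions on $N$, the expression $q^{(\lambda,\mu)}$ defines a perfect pairing on $P/NP=Q/NQ$ with values in the $N$-th roots of unity.

Let $\OO$ be the Hopf algebra spanned by the matrix coefficients $[\varphi,v]$, where $v\in X$, $\varphi\in X^*$ and $X\in\mathcal C$. The algebra $U$ acts on each of the two entries. We use the following standard facts \cite{Lu,Ly,APW,DL}.

\begin{itemize}
\item[(Q1)] The category $\mathcal C$ is ribbon and its $R$-matrix lies in $\uu\otimes\uu$. It is the product of the operator $q^{\pm(\lambda,\mu)}$ and of $1+\sum_{\beta>0}\Theta_\beta$, where $\Theta_\beta\in\uu^-_{-\beta}\otimes\uu^+_\beta$. For $\alpha$ simple, $\Theta_\alpha$ is a non-zero multiple of $F_\alpha\otimes E_\alpha$. Moreover $\uu$ is factorizable: the elements $(f\otimes\mathrm{id})(R_{21}R)$, $f\in\OO$, span $\uu$.
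\item[(Q2)] Frobenius pull-back embeds $\mathrm{Rep}(G)$ in $\mathcal C$ and multiplies weights by $N$. On its image, $\uu$ acts trivially and $E_\alpha^{(N)},F_\alpha^{(N)}$ act as the Chevalley generators.
\item[(Q3)] The algebra $\OO$ is a domain, finite and projective of rank $N^{\dim G}$ over its central subalgebra $\C[G]$. Write $\OO_h$ for its fiber at $h\in G$. Then $\OO_1=\uu^*$, and each $\OO_h$ is Galois: the left (or right) multiplications, composed with either action of $\uu$, span $\End(\OO_h)$.
\item[(Q4)] For $\lambda$ dominant, the Weyl module $W(\lambda)$, with highest weight vector $v_\lambda$, has the classical character. The elements of $\OO$ which are of highest weight $\lambda$ in the second entry are the $[\varphi,v_\lambda]$ with $\varphi\in W(\lambda)^*$.
\end{itemize}

\subsection{Stated skein algebras}

Let $\bS$ be open. Consider $\mathcal C$-colored ribbon graphs in $(\Sigma\setminus\mathcal P)\times(0,1)$ whose ends lie over the boundary arcs, at distinct heights over each of them. A \textit{state} at a boundary arc is a vector in the tensor product of the colors of its ends, read from top to bottom.

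\begin{definition}
The algebra $\Sk=\Sk(\bS)$ is spanned by the isotopy classes of stated ribbon graphs, multilinearly in the states, subject to two kinds of relations. The Reshetikhin--Turaev relations hold in balls. A part of a graph lying in a collar of a boundary arc may be erased, provided that the corresponding morphism is applied to the state. The product $xy$ places $x$ above $y$.
\end{definition}

Acting on states makes $\Sk$ a $U^{\otimes k}$-module algebra. In particular it is graded by $P^k$. An oriented arc $e$ joining boundary arcs defines a linear map $e:\OO\to\Sk$, which sends $[\varphi,v]$ to $e$ with state $v$ at its source and $\varphi$ at its target. If the two ends lie on the same boundary arc, we fix their height order.

A \textit{system of arcs} is a family of disjoint arcs such that $\Sigma\setminus\mathcal P$ retracts onto the union of these arcs and the boundary arcs. If there are $m$ inner punctures, a system has $d+m$ arcs, and each complementary region contains exactly one puncture. The following properties are well known \cite{BBJ,LS,Ha,BFR1}.

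\begin{itemize}
\item[(S1)] \textit{Height exchange.} Two consecutive heights over a boundary arc can be exchanged by applying the braiding or its inverse to the two states. Which one is used depends on the order of the two ends along the boundary arc.
\item[(S2)] \textit{Parallel arcs.} The product $e(f)e(f')$ is the image under $e$ of the product of $f$ and $f'$ in a fixed order, after a braiding has been applied to the two states at one end of $e$. This undoes a half twist, and either end may be used. If both ends lie on the same boundary arc, one must first exchange the lower end of $e(f)$ with the upper end of $e(f')$.
\item[(S3)] \textit{Normal form.} For any ordering $e_1,\dots,e_{d+m}$ of a system of arcs, the map $f_1\otimes\dots\otimes f_{d+m}\mapsto e_1(f_1)\cdots e_{d+m}(f_{d+m})$ is a linear isomorphism $\OO^{\otimes(d+m)}\to\Sk$. The inverse cuts the surface along the dual arcs and evaluates the graph in each of the resulting discs.
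\end{itemize}

By (Q1) and (Q2), graphs colored by $\mathrm{Rep}(G)$ are central. They span the ring of functions on the variety $\mathcal R\cong G^{d+m}$ of shadows, and the normal form is linear over this ring. So $\Sk$ is finite over $\C[\mathcal R]$, and its irreducible representations with shadow $\rho$ are the simple modules of the fiber $\Sk_\rho$. As a vector space, $\Sk_\rho\cong\bigotimes_e\OO_{\rho(e)}$. We write $\mathcal B$ for the algebra of the monogon with one inner puncture, for which $\mathcal R=G$.

\subsection{Gauge transformations}

The group $G^k$ acts on $\mathcal R$ by changing the trivializations. The algebra $\uu^{\otimes k}$ acts trivially on $\C[\mathcal R]$, so it acts on each fiber. In particular $\Sk_\rho$ is graded by
$$\Gamma:=(P/NP)^k.$$
An ideal of $\Sk_\rho$ is \textit{graded} if it is homogeneous for this grading, and \textit{stable} if it is preserved by $\uu^{\otimes k}$. Ideals are two-sided, and we identify them with their preimages in $\Sk$.

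\begin{lemma}\label{lemma_gauge}
Each $h\in G^k$ induces a bijection $I\mapsto h\cdot I$ from the stable ideals of $\Sk_\rho$ to those of $\Sk_{h\cdot\rho}$. It preserves inclusions, products and codimensions. If $h$ is the root element $x_\alpha(t)$ at one boundary arc, then $h\cdot I=\exp(tE_\alpha^{(N)})I$.
\end{lemma}

\begin{proof}
Let $\mathcal D_h$ be the dual of the fiber of $\OO^{\otimes k}$ at $h$. It is a subcoalgebra of the finite dual of $\OO^{\otimes k}$, so it acts on $\Sk$. We have $\mathcal D_1=\uu^{\otimes k}$ and $\mathcal D_h\mathcal D_{h'}\subset\mathcal D_{hh'}$, and $\xi(zx)=(h\cdot z)\,\xi(x)$ for $\xi\in\mathcal D_h$, $z\in\C[\mathcal R]$ and $x\in\Sk$.

By (Q2), the elements $\exp(tE^{(N)}_\alpha)$ and $\exp(tF_\alpha^{(N)})$ lie in $\mathcal D_{x_{\alpha}(t)}$ and $\mathcal D_{x_{-\alpha}(t)}$. These root elements generate $G$. Hence each $\mathcal D_h$ contains an element $\gamma$ with an inverse in $\mathcal D_{h^{-1}}$, and $\mathcal D_h=\gamma\mathcal D_1=\mathcal D_1\gamma$.

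Set $h\cdot I:=\mathcal D_hI=\gamma I$. This is a stable subspace with the same codimension as $I$, and $h^{-1}\cdot(h\cdot I)=I$. It is an ideal because
$$(\xi x)y=\sum\xi_{(1)}\bigl(x\,S(\xi_{(2)})y\bigr),\qquad y(\xi x)=\sum\xi_{(2)}\bigl((S^{-1}(\xi_{(1)})y)\,x\bigr).$$
Finally $h\cdot(IJ)\subset(h\cdot I)(h\cdot J)$, and the same inclusion for $h^{-1}$ gives equality.
\end{proof}

Gauge transformations do not preserve arbitrary ideals, and the algebras $\Sk_\rho$ and $\Sk_{h\cdot\rho}$ need not be isomorphic.

\section{Corner arcs and Bruhat cells}\label{sec_corner}

Suppose that an end of a graph lies near one extremity of a boundary arc, beyond all other ends. By (Q1) and (S1), changing its height acts on its state through one of the two Borel subalgebras of $\uu$. We call the extremity \textit{positive} if this subalgebra is $\uu^{\geq0}$ and \textit{negative} otherwise. Each boundary arc has one extremity of each kind.

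A boundary puncture $c$ is the positive extremity of a boundary arc $a_+$ and the negative extremity of a boundary arc $a_-$, possibly equal to $a_+$. The \textit{corner arc} $\kappa$ runs around $c$ from $a_+$ to $a_-$. Gauge transformations act on its holonomy by $\rho_c\mapsto h_{a_-}\rho_ch_{a_+}^{-1}$.

Let $v$ and $\varphi$ have weights $\lambda$ and $\mu$, and let $x\in\Sk$ have weight $\nu_\pm$ at $a_\pm$. We may draw $x$ disjoint from $\kappa$. Moving $\kappa$ from above $x$ to below it gives
\begin{equation}\label{eq_comm}
\kappa[\varphi,v]\,x=q^{\epsilon((\lambda,\nu_+)-(\mu,\nu_-))}\,x\,\kappa[\varphi,v]+\sum x'\,\kappa[\xi^-\varphi,\xi^+v].
\end{equation}
Here the sign $\epsilon$ depends only on conventions, and the $\xi^\pm\in\uu^\pm$ are homogeneous and not both of degree zero. In the term $(\xi^-,\xi^+)=(F_\alpha,1)$, the element $x'$ is a non-zero multiple of $E_\alpha x$, with $E_\alpha$ acting at $a_-$. In the term $(1,E_\alpha)$, it is a non-zero multiple of $F_\alpha x$, with $F_\alpha$ acting at $a_+$.

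\begin{notations}
Fix $\rho$ and write $w=w_c$. For $\lambda$ dominant, let $\varphi_{w,\lambda}\in W(\lambda)^*$ be a non-zero vector of the extremal weight $-w\lambda$, and set $\Delta_{c,\lambda}:=\kappa[\varphi_{w,\lambda},v_\lambda]$.
\end{notations}

\begin{proposition}\label{prop_corner}
The following hold in $\Sk_\rho$.
\begin{enumerate}
\item The element $\Delta_{c,\lambda}^N$ is a non-zero scalar.
\item If $\varphi\in W(\lambda)^*$ has weight $\mu\not\geq-w\lambda$, then $\kappa[\varphi,v_\lambda]$ lies in the Jacobson radical.
\item Modulo the radical, $\Delta_{c,\lambda}\,x=q^{\epsilon((\lambda,\nu_+)+(w\lambda,\nu_-))}\,x\,\Delta_{c,\lambda}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $f=[\varphi,v_\lambda]$ with $\varphi$ of weight $\mu$. We apply (S2), placing the half twist at the source of $\kappa$. In every braiding involved, the raising part of the $R$-matrix acts on a highest weight vector. So $\kappa(f)^j$ equals $\kappa(f^j)$ up to a power of $q$.

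(1) Take $\varphi=\varphi_{w,\lambda}$. Then $f^N$ is non-zero, has highest weight $N\lambda$ in the second entry, and has weight $-Nw\lambda$ in the first. By (Q4) such elements form a line. This line contains the classical generalized minor attached to $w$ and $\lambda$, which vanishes nowhere on $B^-wB^+$.

(2) Let $f^n+z_1f^{n-1}+\dots+z_n=0$ be the minimal equation of $f$ over the fraction field of $\C[G]$. Since $\C[G]$ is normal, each $z_j$ lies in $\C[G]$. The homogeneous component of this equation of weights $(n\mu,n\lambda)$ is again a monic equation of degree $n$. By uniqueness, $z_j$ has weights $(j\mu,j\lambda)$. Applying $E_\alpha^{(N)}$ to the second entry gives an equation of smaller degree, so $E^{(N)}_\alpha z_j=0$.

Thus, if non-zero, $z_j$ is a classical function $h\mapsto\psi(hv')$, where $v'$ is a highest weight vector of weight $j\lambda/N$ and $\psi$ has weight $j\mu/N$. For $h\in B^-wB^+$, all weights of $hv'$ are at most $jw\lambda/N$. Since $\mu\not\geq-w\lambda$, we get $z_j(\rho_c)=0$. Hence $\kappa(f)$ is nilpotent in $\Sk_\rho$.

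Now let $M$ be a simple $\Sk_\rho$-module. The condition on $\mu$ is preserved when $\mu$ decreases. By induction on $\mu$, we may therefore assume that the sum in \eqref{eq_comm} acts by zero on $M$. Then the kernel of $\kappa(f)$ is a submodule. It is non-zero by nilpotency, so it equals $M$.

(3) This follows from (2) and \eqref{eq_comm}.
\end{proof}

\begin{lemma}\label{lemma_bigcell}
If $w_c=1$ for every $c$, then every graded ideal of $\Sk_\rho$ is stable.
\end{lemma}

\begin{proof}
Let $x$ be a homogeneous element of a graded ideal $I$, and let $\lambda$ be the fundamental weight attached to a simple root $\alpha$. For $\kappa[E_\alpha\varphi_{1,\lambda},v_\lambda]$, the sum in \eqref{eq_comm} reduces to a non-zero multiple of $(E_\alpha x)\Delta_{c,\lambda}$. Since $\Delta_{c,\lambda}$ is invertible, $I$ is preserved by $E_\alpha$ acting at $a_-$. Using $\kappa[\varphi_{1,\lambda},F_\alpha v_\lambda]$, we see that it is preserved by $F_\alpha$ acting at $a_+$. Every boundary arc occurs once as $a_+$ and once as $a_-$.
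\end{proof}

\section{The stable ideals}\label{sec_stable}

For $h$ in the big cell $B^-B^+$, the fiber $\mathcal B_h$ is the quotient of the De Concini--Kac algebra by the corresponding character of its Frobenius center (see \cite{GJS,BFR2}). Every conjugacy class meets the big cell. For an inner puncture $p$, we choose a conjugate $h\in B^-B^+$ of the holonomy around $p$ and take $U_p:=\mathcal B_h$. This section is devoted to the following statement.

\begin{proposition}\label{prop_stable}
There are pairwise distinct stable ideals $I_L\subset\Sk_\rho$, indexed by the labellings, such that:
\begin{enumerate}
\item $I_L$ has codimension $N^{d\dim G}\prod_p(\dim L_p)^2$;
\item the intersection of the $I_L$ is nilpotent;
\item each $I_L$ is maximal among the proper stable ideals.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{lemma_monogon}
Proposition \ref{prop_stable} holds for the once-punctured monogon.
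\end{lemma}

\begin{proof}
By Lemma \ref{lemma_gauge}, we may assume that the holonomy $h$ lies in the big cell. By \eqref{eq_comm}, conjugation by $\Delta_{c,\lambda}$ multiplies an element of weight $\nu$ by $q^{2\epsilon(\lambda,\nu)}$. So every ideal of $\mathcal B_h$ is graded, and hence stable by Lemma \ref{lemma_bigcell}. We take for $I_L$ the annihilator of $L$.
\end{proof}

In general, we choose a system of arcs which contains, for each inner puncture $p$, a loop $e_p$ bounding a monogon whose only puncture is $p$. We call these $m$ arcs \textit{peripheral} and the other $d$ arcs \textit{ordinary}. All complementary regions other than the $m$ monogons contain a boundary puncture.

\begin{lemma}\label{lemma_encircle}
Let $I$ be a stable ideal and $e$ an arc of the system. Write $\Sk_\rho=\OO_{\rho(e)}\otimes C$ using a normal form in which $e$ comes first.
\begin{enumerate}
\item If $e$ is ordinary, then $I$ is preserved by the action of $\uu$ on the state of any end of $e$ which is the highest on its boundary arc.
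\item If $e$ is peripheral, then $I$ is preserved by the diagonal action of $\uu$ on the two states of $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x$ be in normal form. Add a strand, with arbitrary color and states, which starts above $x$ on the relevant boundary arc, goes once around the given end of $e$, and returns above $x$. In case (2), let it go around both ends of $e$ together. Evaluating in a collar, we see that this operation applies an element $(f\otimes\mathrm{id})(R_{21}R)$ to the encircled states. By factorizability, it is enough to show that the operation preserves $I$.

Stretch the new strand vertically, so that it consists of parts above $x$, a part below $x$, and two vertical segments. These segments lie over complementary regions which contain boundary punctures. We can therefore move each of them, without crossing $x$, into a collar of a boundary arc, next to a boundary puncture. There it can be erased. This creates one end above $x$ and one end below $x$, and changes the state by a coevaluation followed by a braiding.

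The operation thus takes the form $x\mapsto\sum y'(\xi x)y''$, where $y',y''\in\Sk$ and $\xi\in\uu^{\otimes k}$ do not depend on $x$. Such a map preserves $I$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_stable}]
Each $e_p$ defines an algebra morphism $\mathcal B_{\rho(e_p)}\to\Sk_\rho$. No end of another arc lies between the two ends of $e_p$. So by (S1), a stable ideal $J$ of $\mathcal B_{\rho(e_p)}$ satisfies
\begin{equation}\label{eq_normal}
e_p(J)\,\Sk_\rho=\Sk_\rho\,e_p(J).
\end{equation}
Let $J_{L_p}$ be the ideals given by Lemma \ref{lemma_monogon}, and set $I_L:=\sum_pe_p(J_{L_p})\Sk_\rho$. By the normal form,
\begin{equation}\label{eq_quotient}
\Sk_\rho/I_L\cong\bigotimes_{e\text{ ordinary}}\OO_{\rho(e)}\otimes\bigotimes_p\mathcal B_{\rho(e_p)}/J_{L_p}
\end{equation}
as vector spaces, for any ordering of the arcs. This proves (1) and shows that the $I_L$ are distinct. It also shows that $\bigcap_LI_L$ is generated by the images of the nilpotent ideals $\bigcap_{L_p}J_{L_p}$. Together with \eqref{eq_normal}, this proves (2).

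For (3), let $I$ be a non-zero stable ideal of $\Sk_\rho/I_L$. For a set $\mathcal E$ of arcs, let $C_{\mathcal E}$ be the subalgebra formed by the factors of \eqref{eq_quotient} indexed by $\mathcal E$. It suffices to show that $I\cap C_{\mathcal E}\neq0$ implies $I\cap C_{\mathcal E\setminus e}\neq0$ for $e\in\mathcal E$, since then $1\in I$.

Put $e$ first and write $C_{\mathcal E}=C_e\otimes C_{\mathcal E\setminus e}$. We claim that $I\cap C_{\mathcal E}$ is preserved by $\End(C_e)\otimes\mathrm{id}$. It then has the form $C_e\otimes I'$ with $I'\neq0$, and contains $1\otimes I'$, as required.

Suppose that $e$ is ordinary. By Lemma \ref{lemma_encircle}, we may act by $\uu$ on the state of one end of $e$, the upper one if they share a boundary arc. We may also multiply on the left by $e(f)$. By (S2), this multiplication differs from the product of $\OO$ by invertible $R$-matrices which act only on $f$ and on that state. Hence these operators generate the multiplications of $\OO_{\rho(e)}$, and the claim follows from (Q3).

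Suppose that $e$ is peripheral. The subspace $I\cap C_{\mathcal E}$ is preserved by $\uu\otimes1$, by Lemma \ref{lemma_encircle}, and by the diagonal action of $\uu$ at the base of $e$. So it is preserved by $\uu\otimes\uu$. Right multiplication by $C_e$ differs from right multiplication on the first tensor factor by an $R$-matrix, which we can therefore undo. So we may apply to the first factor both multiplications and the action of $\uu$. Since $C_e$ has no proper non-zero stable ideal, these operators generate $\End(C_e)$ by Burnside's theorem.
\end{proof}

\section{The classification for open surfaces}\label{sec_classification}

For a finite dimensional algebra $A$ we write $\overline A:=A/\rad A$. If $A$ is $\Gamma$-graded then so is $\overline A$, because the grading comes from a finite group of automorphisms. We call a graded algebra \textit{graded-simple} if it has no proper non-zero graded ideal.

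\begin{proposition}\label{prop_graded_simple}
Let $I$ be maximal among the proper stable ideals of $\Sk_\rho$, and set $A:=\Sk_\rho/I$. Then $\overline A$ is graded-simple, of dimension $N^{-\sum_cl(w_c)}\dim A$.
\end{proposition}

\subsection{Passing to an adjacent cell}

Suppose that $w=w_c\neq1$, and choose a simple root $\alpha$ with $s_\alpha w<w$. Let $h\in G^k$ be $x_\alpha(-1)$ at the boundary arc $a_-$ of $c$, and trivial elsewhere. Set $\rho':=h\cdot\rho$.

Since $w^{-1}\alpha<0$, we have $x_\alpha(-1)B^-wB^+\subset B^-s_\alpha wB^+$. Right multiplication by $x_\alpha(1)$ preserves every cell. So the cells of $\rho'$ are those of $\rho$, except that $w_c$ is replaced by $s_\alpha w_c$. This remains true when $a_+=a_-$.

In this subsection, $E_\alpha$ and $K_\alpha$ act on $\Sk$ at the boundary arc $a_-$. For a graded quotient $A$ of $\Sk$, let $A[X]$ be the skew polynomial algebra with relation $xX=XK_\alpha(x)$. We give $X$ the degree $-\alpha$ at $a_-$.

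\begin{lemma}\label{lemma_wall}
Let $I$ be a stable ideal of $\Sk_\rho$, and set $A:=\Sk_\rho/I$ and $A':=\Sk_{\rho'}/(h\cdot I)$. There is an isomorphism of graded algebras
$$\overline{A'}\cong\overline A[X]/(X^N-1).$$
\end{lemma}

\begin{proof}
Write $q_\alpha=q^{(\alpha,\alpha)/2}$ and $\partial_j:=q_\alpha^{j(j-1)/2}E_\alpha^{(j)}$. The coproduct formula for divided powers reads
$$\partial_n(xy)=\sum_{i+j=n}K_\alpha^j\partial_i(x)\,\partial_j(y).$$
Therefore $\theta(x):=\sum_{j\geq0}X^j\partial_j(x)$ defines a morphism of graded algebras $\theta:\Sk\to\Sk[X]$.

Set $\gamma:=\exp(E^{(N)}_\alpha)=\sum_iE_\alpha^{(Ni)}$. For $0\leq j<N$ we have $\partial_{j+Ni}=\partial_jE_\alpha^{(Ni)}$, so
$$\theta(x)\equiv\sum_{j=0}^{N-1}X^j\partial_j(\gamma x)\pmod{X^N-1}.$$
Since $I$ is stable, all coefficients lie in $I$ if and only if $\gamma x\in I$. By Lemma \ref{lemma_gauge}, this means that $x\in h\cdot I$. Hence $\theta$ embeds $A'$ in $A[X]/(X^N-1)$. The radical of $A$ is preserved by $K_\alpha$, so it generates a nilpotent ideal of this algebra. Thus the induced morphism
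$$\overline\theta:A'\longrightarrow\overline A[X]/(X^N-1)$$
has nilpotent kernel. Its target is semisimple by Maschke's theorem. It remains to prove that $\overline\theta$ is surjective.

Choose $\lambda$ dominant such that the non-negative integer $n:=-\langle w\lambda,\alpha^\vee\rangle$ is not divisible by $N$. Set $\Delta:=\Delta_{c,\lambda}$ and $y:=\kappa[F_\alpha\varphi_{w,\lambda},v_\lambda]$. For $j>0$, the weight $-w\lambda+j\alpha$ does not occur in $W(\lambda)^*$. Also $E_\alpha F_\alpha\varphi_{w,\lambda}=[n]_{q_\alpha}\varphi_{w,\lambda}\neq0$. Consequently
$$\theta(\Delta)=\Delta,\qquad\theta(y)=y+tX\Delta\quad\text{with }t\in\C^*.$$
These formulas also hold when $a_+=a_-$, because $v_\lambda$ is a highest weight vector. By Proposition \ref{prop_corner}, $y$ vanishes in $\overline A$ and $\Delta^N$ is a non-zero scalar. So $X$ lies in the image of $\overline\theta$.

Finally, for $0\neq x\in\Sk$ let $\delta(x)$ be the largest $j$ with $\partial_jx\neq0$. For $j>0$, the element $\partial_jx$ is zero or has smaller $\delta$. The identity $x=\theta(x)-\sum_{j>0}X^j\partial_jx$ shows, by induction on $\delta$, that the image of $\overline\theta$ contains $\overline A$.
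\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_graded_simple}]
We use induction on $\sum_cl(w_c)$. If this sum is zero, then $A$ is graded-simple by Lemma \ref{lemma_bigcell}. Its radical is graded, so it vanishes.

Otherwise we apply Lemma \ref{lemma_wall}. By Lemma \ref{lemma_gauge}, the ideal $h\cdot I$ is maximal among the proper stable ideals and $\dim A'=\dim A$, so the induction hypothesis applies to $A'$. We have $\dim\overline{A'}=N\dim\overline A$, which gives the dimension. A proper non-zero graded ideal of $\overline A$ is preserved by $K_\alpha$, so it would generate a proper non-zero graded ideal of $\overline{A'}$.
\end{proof}

\subsection{Counting the simple modules}

\begin{proof}[Proof of Theorem \ref{theorem1}]
By Proposition \ref{prop_stable}, the ideals $I_L$ are pairwise comaximal and their intersection is nilpotent. So each simple $\Sk_\rho$-module is annihilated by exactly one of them. Fix $L$ and set $A:=\Sk_\rho/I_L$. By Propositions \ref{prop_stable} and \ref{prop_graded_simple}, the algebra $\overline A$ is graded-simple, of dimension
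$$N^{d\dim G-\sum_cl(w_c)}\prod_p(\dim L_p)^2.$$
The $N$-torsion subgroup of $T^k$, which is dual to $\Gamma$, therefore permutes the simple factors of $\overline A$ transitively. It follows that these factors have the same dimension, and that each homogeneous component of the center of $\overline A$ has dimension at most one. We must show that exactly $|Z_\rho|$ degrees occur in the center.

Define an isometry $S$ of $\Gamma$ by $(S\lambda)_{a_-}:=w_c\lambda_{a_+}$, for each boundary puncture $c$ with adjacent arcs $a_\pm$. Going around each boundary component identifies $\ker(1+S)$ with $Z_\rho$. For $\lambda\in\Gamma$, choose dominant lifts of its components and set
$$\Delta_\lambda:=\prod_c\Delta_{c,\lambda_{a_+}}\in\overline A.$$
By Proposition \ref{prop_corner}, this element is invertible and has degree $(1-S)\lambda$. Conjugation by it multiplies an element of degree $\nu$ by $q^{\epsilon((1+S)\lambda,\nu)}$.

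If a non-zero central element has degree $\nu$, then $\nu$ is orthogonal to the image of $1+S$. So $\nu\in\ker(1+S^{-1})=\ker(1+S)$. Conversely, if $\lambda\in\ker(1+S)$, then $\Delta_\lambda$ is central of degree $2\lambda$. Since $N$ is odd, the $\Delta_\lambda$ with $\lambda\in\ker(1+S)$ form a basis of the center.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary1}]
Simple $U_p$-modules have dimension at most $N^{|\Phi|/2}$, with equality for generic holonomy \cite{DKP}. A boundary component $b$ contributes the factor $N^{-l_b}|Z_b|^{-1}$ to the squared dimension, where $l_b:=\sum_{c\in b}l(w_c)$.

If $b$ has an odd number of punctures, this factor is at most $1$, with equality exactly when $l_b=0$.

If the number is even, let $w$ be the product of the $w_c$, and let $J$ be the set of simple roots occurring in their reduced words. Then $(1-w)P\subset\mathbb ZJ$, so $|Z_b|\geq N^{r-|J|}\geq N^{r-l_b}$. Equality requires $|J|=l_b$. Conversely, if $|J|=l_b$ then $w$ is a Coxeter element for $J$, so $(1-w)P=\mathbb ZJ$ and equality holds.

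A generic $\rho$ attains all these bounds at once.
\end{proof}

\begin{example}
For the bigon, $d=1$ and Theorem \ref{theorem1} recovers the results of \cite{DL,DP}. For $G=\mathrm{SL}_2$, the bad arc at $c$ is $\kappa[\varphi_{1,\lambda},v_\lambda]$ with $\lambda$ the fundamental weight. By Proposition \ref{prop_corner}, the simple modules of the reduced algebra are those with $w_c=-1$ for all $c$. Then $|Z_b|=N$ for all $b$, and the generic dimension is $N^{3g-3+|\mathcal P|+n_\partial}$, as found in \cite{Ko}.
\end{example}

\section{Closed surfaces}\label{sec_closed}

Let $\bS$ be closed. Form an open surface with one boundary arc, by enlarging a puncture $p_0$ to a boundary component or, if $\mathcal P=\emptyset$, by removing a disc. Let $\mathcal A$ be its stated skein algebra. Its corner arc defines an algebra morphism $\kappa:\mathcal B\to\mathcal A$. Let $\varepsilon:\mathcal B\to\C$ be the morphism obtained by filling in the puncture. Following \cite{GJS,BFR2}, we set
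$$\mathcal H:=\begin{cases}\mathcal A^{\uu}&\text{if }\mathcal P\neq\emptyset,\\ \bigl(\mathcal A/\mathcal A\,\kappa(\ker\varepsilon)\bigr)^{\uu}&\text{if }\mathcal P=\emptyset,\end{cases}\qquad\qquad\Sk(\bS):=\mathcal H^G .$$
Thus $\mathcal H$ is a $G$-equivariant coherent sheaf of algebras on $Y:=\Hom(\pi_1(\Sigma\setminus\mathcal P),G)$, and $\Sk(\bS)$ is finite over $\C[Y]^G$.

We use two facts about $\mathcal B$ \cite{GJS,BFR2}. First, over the big cell, $\mathcal B$ is the De Concini--Kac algebra with Cartan part generated by the $K_{2\lambda}$. Its fibers $\mathcal B_h$ are $\uu$-Galois objects, hence self-injective, and $\mathcal B_1=\uu$. Second, $\kappa$ is a quantum moment map: if the boundary holonomy $h$ of $\rho$ lies in the big cell, then $\uu$ acts on $\mathcal A_\rho$ by conjugation through $\kappa:\mathcal B_h\to\mathcal A_\rho$.

For such a $\rho$ the group $Z_\rho$ is trivial. So Theorem \ref{theorem1} gives exactly one simple $\mathcal A_\rho$-module $V_L$ for each labelling $L$ of the punctures other than $p_0$. If $\m\mathcal P=\emptyset$, then $\mathcal A_\rho=\End(V)$ for a single module $V$.

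\begin{definition}\label{def_H}
Conjugate $\rho$ so that its boundary holonomy $h$ lies in the big cell. If $\mathcal P\neq\emptyset$, we set $H(\rho,L):=\Hom_{\mathcal B_h}(L_{p_0},V_L)$. If $\mathcal P=\emptyset$, then $h=1$ and we set $H(\rho):=V^{\uu}$.
\end{definition}

\subsection{Shadows with toral stabilizer}

Suppose that the identity component of $R_\rho$ is a torus. We conjugate $\rho$ so that this torus lies in $T$. Then $h$ lies in the Levi subgroup centralizing it, and a further conjugation inside this subgroup puts $h$ in the big cell.

\begin{lemma}\label{lemma_projective}
In this situation, each $V_L$ is a projective $\mathcal B_h$-module.
\end{lemma}

\begin{proof}
Let $M=\mathsf N^-h\,\mathsf N^+$, where $\mathsf N^\pm$ is the unipotent radical of $B^\pm$. The restriction $\mathcal B_M$ of $\mathcal B$ to the affine space $M$ is the De Concini--Kac algebra in which the elements $K^N_{2\lambda}$ have been specialized. It is free over $\C[M]$. It is noetherian of finite global dimension, because the graded algebra of its De Concini--Kac filtration \cite{DKP} is the skew group algebra of a finite group over a quantum affine space.

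By Gulliksen's theorem (see \cite{Gu,NP}), for a finite dimensional $\mathcal B_h$-module $V'$, the space $\Ext^\bullet_{\mathcal B_h}(V_L,V')$ is therefore finitely generated over the polynomial algebra on $T_hM$, placed in degree two. A tangent vector acts through the obstruction in $\Ext^2(V_L,V_L)$ to deforming $V_L$ to first order in that direction. We show that these obstructions vanish. Then $V_L$ has finite projective dimension, and it is projective because $\mathcal B_h$ is self-injective.

Deform $\rho$ while keeping the holonomies at the punctures $p\neq p_0$ in their conjugacy classes. The ideals $J_{L_p}$ deform by the gauge transformations of Lemma \ref{lemma_gauge}, which depend polynomially on the root parameters. By \eqref{eq_quotient}, we get a flat deformation of the matrix algebra $\mathcal A_\rho/I_L$, and hence of $V_L$.

By Poincar\'e duality \cite{Go}, the resulting variations of $h$, translated to the Lie algebra, fill the orthogonal complement of $\mathrm{Lie}(R_\rho)$. This complement contains $\mathfrak n^-+\mathrm{Ad}(h)\mathfrak n^+\cong T_hM$, since $\mathrm{Lie}(R_\rho)$ lies in $\mathrm{Lie}(T)$ and is fixed by $h$.
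\end{proof}

Let $Y'\subset Y$ be the set of $\rho$ such that $\mathcal A_\rho$ is a projective $\uu$-module. It is open. It is also $G$-invariant, because the elements $\gamma$ in the proof of Lemma \ref{lemma_gauge} normalize $\uu$.

Over $Y'$, the sheaf $\mathcal H$ is locally free and its formation commutes with specialization. Its fiber $\mathcal H_\rho$ is $\mathcal A_\rho^{\uu}$ if $\mathcal P\neq\emptyset$, and $\End(V^{\uu})$ if $\mathcal P=\emptyset$. In the first case this is the exactness of invariants on projective modules. In the second, $\mathcal A|_{Y'}$ is \'etale locally $\End(\mathbf V)$ for a family $\mathbf V$ of projective $\uu$-modules, and the quotient by $\kappa(\ker\varepsilon)$ is $\Hom(\mathbf V^{\uu},\mathbf V)$.

\begin{proof}[Proof of Theorem \ref{theorem2}(1)]
We first check that $\rho\in Y'$ and that the simple $\mathcal H_\rho$-modules are the non-zero $H(\rho,L)$, without repetition. If $\mathcal P=\emptyset$, this is immediate from Lemma \ref{lemma_projective}.

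If $\mathcal P\neq\emptyset$, the moment map identifies the smash product $\mathcal A_\rho\#\uu$ with $\mathcal A_\rho\otimes\mathcal B_h^{op}$. Its simple modules are the spaces $\Hom_\C(L_{p_0},V_L)$, whose $\uu$-invariants are the $H(\rho,L)$. These modules are projective over $\uu$, by Lemma \ref{lemma_projective} and because $\mathcal B_h$ is Galois. So every finite dimensional module over the smash product is projective over $\uu$, and $\rho\in Y'$. The functor of $\uu$-invariants is then exact on such modules. Hence $\mathcal A_\rho$ is a projective module over the smash product, with endomorphism ring $\mathcal H_\rho^{op}$. The simple $\mathcal H_\rho$-modules are therefore the non-zero spaces of invariants of the simple modules.

The orbit of $\rho$ is closed, so $Y'$ contains the preimage of an affine neighborhood of $[\rho]$ in $Y/\!/G$. Since $G$ is reductive, restriction to the orbit is a surjection $\Sk(\bS)\to\mathcal H_\rho^{R_\rho}$. Let $x$ lie in its kernel. The characteristic polynomial of multiplication by $x$ on $\mathcal H$ has invariant coefficients, and all but the leading one vanish at $\rho$. So $x$ is nilpotent in the fiber of $\Sk(\bS)$ at $[\rho]$. This fiber thus has the same simple modules as $\mathcal H_\rho^{R_\rho}$.

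Since $R_\rho$ is reductive, $\mathcal H_\rho^{R_\rho}$ maps onto $\bigl(\prod_L\End H(\rho,L)\bigr)^{R_\rho}$ with nilpotent kernel. By Schur's lemma, the latter algebra is the product of the endomorphism algebras of the multiplicity spaces in the statement.
\end{proof}

\subsection{Unpunctured surfaces}

From now on $\mathcal P=\emptyset$. A \textit{graded $\uu$-module} is a $P$-graded module on which $K_\alpha$ acts in degree $\lambda$ by $q^{(\alpha,\lambda)}$. For $f\in\mathbb Z[P]$, let $[f]_N$ be the part of $f$ supported on $NP$. Set
$$\sigma:=\prod_{\alpha\in\Phi}\frac{1-e^{N\alpha}}{1-e^\alpha}=\prod_{\alpha>0}\ \sum_{|j|<N}(N-|j|)\,e^{j\alpha}.$$
This function is non-negative on the compact torus. The coadjoint module $\uu^*$ has character $N^r\sigma$.

\begin{lemma}\label{lemma_character}
If $V$ is a projective graded $\uu$-module with $\ch V=\sigma f$, where $f\in\mathbb Z[P]$, then $\ch V^{\uu}=[f]_N$.
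\end{lemma}

\begin{proof}
Let $Z(\lambda)$ denote the baby Verma modules and $w\cdot0$ the dot action. Characters determine classes in the Grothendieck group of graded modules, so Weyl's denominator formula gives
$$\prod_{\alpha>0}(1-e^{-N\alpha})\,[\C]=\sum_{w\in W}(-1)^{l(w)}[Z(w\cdot0)].$$
Since $V$ is free over $\uu^+$, we have $\ch V^{\uu^+}=\ch V\prod_{\alpha>0}(1-e^{-\alpha})/(1-e^{-N\alpha})$. Applying the exact functor $\Hom_\uu(-,V)$, we obtain
$$\prod_{\alpha>0}(1-e^{N\alpha})\ch V^{\uu}=\Bigl[\prod_{\alpha>0}(1-e^{\alpha})\ch V^{\uu^+}\Bigr]_N=\prod_{\alpha>0}(1-e^{N\alpha})\,[f]_N.\qedhere$$
\end{proof}

Suppose that $\rho$ takes values in $T$. Then $\mathcal A_\rho=\End(V)$ is $P$-graded. So $V$ is a graded $\uu$-module, uniquely up to a shift by $NP$, and up to such shifts its character is constant on the connected variety $T^{2g}$. For the trivial representation, $V$ is Alekseev's module $(\uu^*)^{\otimes g}$ (see \cite{Fa}). We may therefore normalize the grading so that
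\begin{equation}\label{eq_char}
\ch V=(N^r\sigma)^g.
\end{equation}

We also use a theorem of Li \cite{Li}. For $g\geq2$ and $H$ connected semisimple, the connected components of $\Hom(\pi_1\Sigma,H)$ are irreducible, and they are classified by the obstruction class in $\pi_1(H)$.

\begin{proof}[Proof of Theorem \ref{theorem2}(2)]
If $R_\rho=T$, then $\rho$ takes values in $T$. Lemmas \ref{lemma_projective} and \ref{lemma_character} give $\ch H(\rho)=N^{rg}[\sigma^{g-1}]_N$. By (Q2), $T$ acts on the component of degree $N\chi$ through $\chi$. With part (1), this gives the list of irreducible representations and their dimensions.

The function $\sigma$ vanishes at all $N$-torsion points of $T$ other than $1$. Hence
\begin{equation}\label{eq_total}
N^{rg}\sum_\chi m_\chi=N^{rg-r}\sigma(1)^{g-1}=D.
\end{equation}
Since $Y$ is irreducible, the rank of $\mathcal H$ is constant on $Y'$. So $\dim H(\rho)=D$ for all $\rho\in Y'$.
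\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem2}(3)]
Call a shadow \textit{Azumaya} if the fiber of $\Sk(\bS)$ there is $\mathrm{Mat}_D(\C)$. The weights of $\mathcal H$ lie in $Q\cap NP=NQ$, so the center $Z(G)$ acts trivially on $\mathcal H$. Near a shadow with $R_\rho=Z(G)$, the map $Y\to Y/\!/G$ is a principal $G/Z(G)$-bundle by Luna's theorem. Such a shadow is therefore Azumaya, by descent. These shadows are dense, so every fiber has dimension at least $D^2$. It follows that, over the reduced character variety, $\Sk(\bS)$ is locally free near any Azumaya shadow. Hence the Azumaya shadows form an open set.

Now suppose that $R_\rho\neq Z(G)$. Since $R_\rho$ is reductive, after conjugation it contains a non-central element $s\in T$ of finite order. The centralizer $H$ of $s$ is connected and reductive. Let $C$ be an irreducible component of $\Hom(\pi_1\Sigma,H)$ containing $\rho$. We will find $\rho'\in C\cap Y'$ such that $s$ acts non-trivially on $\mathcal H_{\rho'}=\End H(\rho')$. Since $s$ has finite order, the same then holds on the dense open subset $C\cap Y'$ of $C$. At each point of this subset, the eigenspaces of $s$ split a $D$-dimensional $\Sk(\bS)$-module, so the corresponding shadow is not Azumaya. By openness, neither is $\rho$.

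\textit{Choice of $\rho'$.} Under the isogeny $H\to H/Z(H)\times H/[H,H]$, the component $C$ maps onto an irreducible component. Every obstruction class is realized by a commuting pair, because every element of a complex semisimple group is a commutator. By Li's theorem, $C$ therefore contains a representation $\rho'$ whose holonomies on the last handle lie in $T$, one of them being regular in $G$. The product of the commutators on the first $g-1$ handles is then trivial.

By (S1) and (S3), $\mathcal A_{\rho'}$ is the braided tensor product of the algebra $\End(V_1)$ of the first $g-1$ handles and the algebra $\End(V_2)$ of the last one. So $V=V_1\otimes V_2$ as a $\uu$-module. By Lemma \ref{lemma_projective} and \eqref{eq_char} in genus one, $V_2$ is projective and graded, with character $N^r\sigma$. In particular $\rho'\in Y'$.

\textit{The trace of $s$.} The finite group $T_s:=\{t\in T\,|\,t^N\in\langle s\rangle\}$ acts on $\End(V_1)$ and $\End(V)$ through the weights, and $t$ acts on $\mathcal H_{\rho'}$ as the element $t^N$ of $G$. The $N$-torsion subgroup of $T_s$ acts on $V_1$ through the elements $K_\alpha$. These have weight zero, and the quotient of $T_s$ by this subgroup is cyclic. So the action of $T_s$ lifts to $V_1$.

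The trace of $t\in T_s$ on $\OO_h$ does not depend on $h$ in the connected group $H$, so it equals $N^r\sigma(t)$. By the normal form,
$$|\mathrm{tr}(t|V_1)|=(N^r\sigma(t))^{g-1}.$$
The composition factors of $V_1$, for the joint action of $\uu$ and $T_s$, are highest weight modules, so they come from graded $\uu$-modules. We apply Lemma \ref{lemma_character} to their tensor products with $V_2$ and add the results. Since $[f]_N(t)$ is the average of $f$ over the $N$-th roots of $t^N$, we obtain
$$\bigl|\mathrm{tr}(s|H(\rho'))\bigr|=\Bigl|\sum_{t^N=s}\mathrm{tr}(t|V_1)\Bigr|\leq\sum_{t^N=s}(N^r\sigma(t))^{g-1}=N^{rg}\sum_\chi m_\chi\,\chi(s).$$

Choose a root $\alpha$ with $\alpha(s)\neq1$. Since $r\geq2$, it is a sum $\beta+\beta'$ of two roots. The identity $N\alpha=(N-1)\alpha+\beta+\beta'$ shows that $m_\alpha>0$. By \eqref{eq_total}, the right hand side above is strictly smaller than $D$. So $s$ does not act on $H(\rho')$ by a scalar.
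\end{proof}

\begin{remark}
Theorem \ref{theorem2}(2) also holds for $\mathrm{SL}_2$. For $g=2$ it gives one irreducible representation over each non-central diagonal character. For $g\geq3$ it gives several, so the closed surface case of \cite[Theorem 1.2]{KK2} cannot hold as stated. The same decomposition is visible in the $\mathbb Z$-grading of the state spaces of \cite{BCGP}. We have not used any result of \cite{KK2}.
\end{remark}

\end{document}
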